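# Intrinsic and parametric rectifiability of hypersurfaces in the Heisenberg groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the two standard notions of rectifiable hypersurface in the Heisenberg group $\mathbb H^n$: the one of Franchi, Serapioni and Serra Cassano, based on level sets, and the one of Pauls, based on Lipschitz images of subsets of a vertical hyperplane. We prove that the second is strictly stronger, for every $n\ge1$. We also find the threshold between them. The intrinsic Lipschitz graphs with flatness $\beta(r)$ at scale $r$ are all rectifiable in the sense of Pauls if and only if
$$\int_0^1\beta(r)^{4/5}\,\frac{dr}{r}<\infty .$$
The counterexample is a continuous solution of Burgers' equation with continuous source when $n=1$, and a Euclidean $C^1$ cylinder when $n\ge2$.

*Keywords:* Heisenberg group, rectifiability, balance law, Lagrangian parameterization. *MSC:* 28A75, 53C17, 35L60.

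## 1. Introduction

A rectifiable hypersurface of $\mathbb R^n$ can be described by equations or by parameterizations, and the two descriptions agree. In the Heisenberg groups they lead to two different definitions. Whether these are equivalent is a basic question of the theory, going back to [8, 16, 6] and stated as an open problem in [7].

In the first Heisenberg group the question concerns continuous solutions of the balance law
$$\partial_tu+\partial_z(u^2/2)=g,\qquad g\text{ bounded},\tag{1.1}$$
whose graphs are, locally, the intrinsic Lipschitz graphs [4]. Alberti, Bianchini and Caravenna [1] proved, for any $C^2$ flux, that a continuous distributional solution is Lipschitz along a monotone family of characteristics $\chi(t,s)$. They also showed [2] that for (1.1) there may be no absolutely continuous choice of $\chi$. The two notions of rectifiability reflect the two ways of reading the equation:

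- The intrinsic notion is Eulerian. The graph of any continuous solution satisfies it [9].
- The parametric notion is Lagrangian. It asks for families $\chi$ which are Lipschitz in $s$, but only on sets of positive measure. A trajectory may be interrupted for a time $\ell$, and resume with an error of order $\ell^2$.

Because of these interruptions, neither the example of [2] nor the one of Bigolin and Vittone [5], which concerns parameterizations on open sets, decides the question. Positive answers are known for Euclidean $C^1$ surfaces in $\mathbb H^1$ by Cole and Pauls [6], and for smooth hypersurfaces when $n\ge2$ by Antonelli and Le Donne [3]. The strongest result we know of is due to Di Donato, Fässler and Orponen [7]. It covers Hölder continuous horizontal normals and, for $n=1$, solutions of (1.1) which are Hölder in $z$ with exponent above $1/2$. In the other direction, Orponen [14] proved that bi-Lipschitz images of a whole vertical plane of $\mathbb H^1$ are intrinsically rectifiable.

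The purpose of this paper is to settle both implications in every $\mathbb H^n$, and to determine how much flatness a parameterization requires.

We finally mention related constructions. A counterexample in another Carnot group is given in [3]. It relies on uncountably many non-isomorphic tangent groups, whereas the vertical hyperplanes of $\mathbb H^n$ are all isomorphic. Multiscale perturbations which exclude bi-Lipschitz pieces appear, for distances on $\mathbb H^1$, in [11]. Our solution of (1.1) is built by adding long thin waves along characteristics, a scheme taken from Naor and Young [13]; see also [10]. The idea of correcting a parameterization scale by scale on a fat Cantor set comes from [7].

### 1.1. Definitions and Setting

**Notation 1.** The points of $\mathbb H^n$ are $a=(q,p,z)\in\mathbb R^n\times\mathbb R^n\times\mathbb R$, with product $aa'=(q+q',p+p',z+z'+p\cdot q')$. The horizontal gradient $\nabla_H$ has components $\partial_{q_i}+p_i\partial_z$ and $\partial_{p_i}$. The Carnot–Carathéodory distance satisfies
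$$d(a,a')\approx|q'-q|+|p'-p|+|R(a,a')|^{1/2},\qquad R(a,a'):=z'-z-p\cdot(q'-q).$$
We split $q=(t,x)$ and $p=(v,y)$, with $x,y\in\mathbb R^{n-1}$. We write $\mathcal H$ for the $(2n+1)$-dimensional Hausdorff measure of $d$, and $|\cdot|$ for Lebesgue measure.

**Notation 2.** Set $N=\{t=v=0\}$, with points $\xi=(x,y,z)$, and $\mathbb W=\{v=0\}=\mathbb R\times N$. If $n\ge2$, $d_N$ is the Carnot–Carathéodory distance of $N=\mathbb H^{n-1}$. If $n=1$, $d_N=|z'-z|^{1/2}$. Closed balls of $N$ are denoted by $B_N$. On $\mathbb W$ one has $d\approx|t'-t|+d_N$, and $\mathcal H$ is a multiple of Lebesgue measure.

For a compact $A\subset\mathbb R^2$ we set $A_s=\{t:(t,s)\in A\}$ and $A^t=\{s:(t,s)\in A\}$. The *gaps* of $A_s$ are the bounded components of its complement. Differences act on the variable $s$: $\Delta_\sigma\Phi(t,s)=\Phi(t,s+\sigma)-\Phi(t,s)$.

**Definition 3** (Intrinsic Lipschitz graph)**.** A set is *intrinsic Lipschitz* if, for some $L$, any two of its points satisfy
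$$|v'-v|\le L\big(|q'-q|+|y'-y|+|R(a,a')|^{1/2}\big).\tag{1.2}$$
A function $u:\mathbb W\to\mathbb R$ is intrinsic Lipschitz if its graph $S=\{v=u(t,\xi)\}$ is. We denote by $d_u(w,w')$ the bracket in (1.2), evaluated at the points of $S$ above $w,w'\in\mathbb W$.

On such a graph $d\approx d_u$. Since $|\{d_u(w,\cdot)\le r\}|=c\,r^{2n+1}$, the restriction of $\mathcal H$ to $S$ is Ahlfors regular.

**Definition 4** (Rectifiability)**.** An *$\mathbb H$-regular hypersurface* is locally the zero set of a continuous function whose horizontal gradient is continuous and nonzero. A set $E\subset\mathbb H^n$ is:

- *$\mathbb H$-rectifiable* if countably many $\mathbb H$-regular hypersurfaces cover $\mathcal H$-almost all of it;
- *$\mathbb W$-rectifiable* if countably many Lipschitz images of subsets of $\mathbb W$ cover $\mathcal H$-almost all of it;
- *purely $\mathbb W$-unrectifiable* if it meets each such image in an $\mathcal H$-null set.

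Lipschitz maps extend to closures, so it suffices to consider compact domains.

**Definition 5** (Flatness)**.** A *gauge* is a nondecreasing function $\beta:(0,1]\to(0,\infty)$ such that $\beta(r)/\sqrt r$ is nonincreasing. An intrinsic Lipschitz function $u$ is *$\beta$-flat* if there are $C,\bar r>0$ with this property: for all $w\in\mathbb W$ and $r\le\bar r$, some affine function $P(t,x,y)$ satisfies
$$|u-P|\le Cr\beta(r)\quad\text{on }\{d_u(w,\cdot)\le r\}.$$
It is *$\beta$-flat on slices* if, for $w=(t,\xi)$, this is required only on $\{t\}\times B_N(\xi,r)$.

**Notation 6.** Given radii $r_k$ and numbers $\beta_k\in(0,1]$, we set
$$b_k=\beta_kr_k,\qquad T_k=\beta_k^{-3/5}r_k,\qquad \ell_k=\beta_k^{1/5}r_k,\qquad \delta_k=\beta_k^{2/5}.$$
Thus
$$T_kb_k=\ell_k^2=\delta_kr_k^2,\qquad \ell_k/T_k=\delta_k^2=\beta_k^{4/5}.\tag{1.3}$$

### 1.2. Overview of the results

#### 1.2.1. Auxiliary observations

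We use the following known results.

**Theorem 7.**

(a) [9] *Intrinsic Lipschitz sets are $\mathbb H$-rectifiable. The subgraph of an intrinsic Lipschitz function on $\mathbb W$ has locally finite horizontal perimeter.*

(b) [8] *Let $S\subset\mathbb H^n$ be closed and $\nu:S\to\mathbb R^{2n}$ continuous. Assume $\nu(a)\cdot(q'-q,p'-p)=o(d(a,a'))$, uniformly for $a,a'\in S$. Then there is a continuous $f$, with continuous horizontal gradient, such that $f=0$ and $\nabla_Hf=\nu$ on $S$.*

(c) [15, 12] *Let $n\ge2$, let $A\subset\mathbb W$ be compact and $F:A\to\mathbb H^n$ Lipschitz. At almost every $w\in A$ there is a homomorphism $L_w:\mathbb W\to\mathbb H^n$, commuting with dilations, such that*
$$d\big(F(w)^{-1}F(w'),L_w(w^{-1}w')\big)=o(d(w,w'))\qquad\text{as }A\ni w'\to w.$$
*The points where $L_w$ does not exist, or is not injective, have $\mathcal H$-null image.*

(d) [17, Ch. VI] *Let $K\subset\mathbb R^n$ be compact, and let $z:K\to\mathbb R$, $p:K\to\mathbb R^n$ satisfy*
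$$|p(q')-p(q)|\le C|q'-q|,\qquad |z(q')-z(q)-p(q)\cdot(q'-q)|\le C|q'-q|^2 .$$
*Then $z=\Phi$ and $p=\nabla\Phi$ on $K$, for some compactly supported $\Phi\in C^{1,1}(\mathbb R^n)$.*

The counterexamples rest on two lemmas, proved in Appendix A.

**Lemma 8.** *Let $j\in\{1,2\}$ and $\Phi,\partial_s^j\Phi\in L^2(\mathbb R^2)$. If $0<\sigma_{k+1}\le\sigma_k/2$, then $\sum_k\sigma_k^{-2j}\|\Delta^{j+1}_{\sigma_k}\Phi\|_2^2<\infty$.*

**Lemma 9.** *Assume $\sum_k\beta_k^{4/5}=\infty$, $\ell_{k+1}\le\ell_k/2$, $T_k\to0$ and $\sigma_k\to0$. Let $A\subset\mathbb R^2$ be compact, let $O_k\subset A$ be measurable with $\liminf|O_k|>0$, and let $E_k\in L^2(\mathbb R^2)$ satisfy $\sum_kr_k^{-4}\|E_k\|_2^2<\infty$. For every $\varepsilon>0$ there are arbitrarily large $k$, and points $(t,s)\in O_k$, such that:*

1. *for $i=0,1,2,3$, the section $A_{s+i\sigma_k}$ contains $t$ and $t+T_k$, and its gaps $J$ between these times satisfy $\sum|J|^2\le\varepsilon\ell_k^2$;*
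2. *$|E_k(t,s)|\le\varepsilon\ell_k^2$ and $|E_k(t+T_k,s)|\le\varepsilon\ell_k^2$.*

#### 1.2.2. Main results

The relevant condition on the gauge is
$$\int_0^1\beta(r)^{4/5}\,\frac{dr}r<\infty.\tag{D}$$
The three theorems below hold for every $n\ge1$.

**Theorem 10.** *Every $\mathbb W$-rectifiable subset of $\mathbb H^n$ is $\mathbb H$-rectifiable.*

**Theorem 11.** *Let $\beta$ be a gauge satisfying* (D)*. If $u$ is intrinsic Lipschitz and $\beta$-flat on slices, then $\mathcal H$-almost all of its graph is covered by countably many bi-Lipschitz images of subsets of $\mathbb W$.*

**Theorem 12.** *Let $\beta$ be a gauge for which* (D) *fails. There is a $\beta$-flat intrinsic Lipschitz function $u:\mathbb W\to\mathbb R$ whose graph is an $\mathbb H$-regular, purely $\mathbb W$-unrectifiable hypersurface. If $n=1$, then $u$ solves* (1.1) *with continuous $g$. If $n\ge2$, then $u$ is a $C^1$ function of $x_1$ alone.*

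In particular the two notions are not equivalent, and the boundary of a set of locally finite perimeter can be purely $\mathbb W$-unrectifiable. For (1.1), the modulus of continuity $|h|^{1/2}|\log|h||^{-\alpha}$ in $z$ guarantees $\mathbb W$-rectifiability exactly when $\alpha>5/4$.

| | $n=1$ | $n\ge2$ |
|---|---|---|
| $\mathbb W$-rectifiable $\Rightarrow$ $\mathbb H$-rectifiable | ✓ §2.2 | ✓ §2.1 |
| $\beta$-flat $\Rightarrow$ $\mathbb W$-rectifiable, if (D) holds | ✓ §3 | ✓ §3 |
| $\beta$-flat and $\mathbb H$-regular $\Rightarrow$ $\mathbb W$-rectifiable, if (D) fails | ✗ §4.2 | ✗ §4.1 |
| Euclidean $C^1$ $\Rightarrow$ $\mathbb W$-rectifiable | ✓ [6] | ✗ §4.1 |

**Remark 13.** Euclidean parameterization theorems involve the exponent $2$, see [18]. Here is a heuristic for $4/5$. At scale $r$, following the characteristics for a time $T$ causes a distortion $T\beta/r$. Undoing it takes an interruption of length $\sqrt{T\beta r}$. Distortions at different scales add in squares, while the fractions of lost time add linearly. The minimum over $T$ of $(T\beta/r)^2+\sqrt{\beta r/T}$ is of order $\beta^{4/5}$.

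## 2. Lipschitz images are intrinsically rectifiable

We prove Theorem 10. Let $A\subset\mathbb W$ be compact and $F:A\to\mathbb H^n$ Lipschitz.

Call $w\in A$ *conical* if, for some integer $L$, inequality (1.2) holds for $a=F(w)$ and $a'=F(w')$ whenever $w'\in A$ and $d(w,w')\le1/L$. Sort the conical points by $L$ and cut them into sets of diameter at most $1/L$. Their image is then a countable union of intrinsic Lipschitz sets, so it is $\mathbb H$-rectifiable. Note also that automorphisms commuting with dilations preserve $\mathbb H$-rectifiability.

### 2.1. The case $n\ge2$

This case is a direct consequence of Theorem 7(c). If $L_w$ is injective, its image misses one of the $2n$ horizontal coordinate axes. After composing with one of finitely many automorphisms, this is the $v$-axis. The homogeneous function $|q|+|y|+|z|^{1/2}$ is then at least $c\,d(w,w')$ at $L_w(w^{-1}w')$. It is therefore at least $c\,d(w,w')/2$ at $F(w)^{-1}F(w')$, for $w'$ near $w$. Since $F$ is Lipschitz, $w$ is conical.

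### 2.2. The case $n=1$: reduction to a Lagrangian form

We say that a Lipschitz map on a compact subset of $\mathbb W$ is *Lagrangian* if it has the form $(t,s)\mapsto(t,U(t,s),G(t,s))$. On its domain one then has
$$|G(t,s')-G(t,s)|\le C|s'-s|,\qquad|G(t',s)-G(t,s)-U(t,s)(t'-t)|\le C|t'-t|^2.\tag{2.1}$$
By McShane's formula on each line and a cutoff, we extend $G$ to a compactly supported Borel function on $\mathbb R^2$, uniformly Lipschitz in $s$. We will use the automorphism $\jmath(t,v,z)=(v,-t,z-tv)$ and the identity
$$R(a,a')=R(a,a'')+R(a'',a')+(v''-v)(t'-t'').\tag{2.2}$$

The next two lemmas complete the proof of Theorem 10.

**Lemma 14.** *Up to an $\mathcal H$-null set, $F(A)$ is a countable union of sets $E$ such that $E$ or $\jmath(E)$ is the image of a Lagrangian map. If $F(A)$ is intrinsic Lipschitz, only the first alternative is needed.*

*Proof.* Denote the points of $A$ by $(\tau,s)$. Extend the components $F_t,F_v$ to Lipschitz functions on $\mathbb W$. At almost every point of $A$ they are differentiable in $\tau$, and $\tau$ is a density point of $A_s$. We consider only such points.

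*1: Nondegenerate points.* Split $\{\partial_\tau F_t\ne0\}$ into countably many pieces, each of width at most $1/j$ for some $j$, at whose points
$$|F_t(\tau',s)-F_t(\tau,s)|\ge|\tau'-\tau|/j\qquad\text{whenever }|\tau'-\tau|\le1/j.$$
Two points of one piece satisfy $|F_t(\tau',s')-F_t(\tau,s)|\ge|\tau'-\tau|/j-C|s'-s|^{1/2}$. Hence $\Theta=(F_t,s)$ is bi-Lipschitz on the closure of the piece, and $F\circ\Theta^{-1}$ is Lagrangian. Where $\partial_\tau F_v\ne0$, the same argument applies to $\jmath\circ F$.

*2: Degenerate points.* Suppose $\partial_\tau F_t(\tau,s)=0$. Fix an integer $m$, and let $\tau'\in A_s$ with $\rho=|\tau'-\tau|$ small. Join $\tau$ to $\tau'$ monotonically in $A_s$ by $m$ steps of length at most $2\rho/m$. Iterating (2.2),
$$|R(F(\tau,s),F(\tau',s))|\le C\rho^2/m+m\,o(\rho^2).$$
Since $m$ is arbitrary, the left side is $o(\rho^2)$. If $\partial_\tau F_v=0$ too, or if $F(A)$ satisfies (1.2), it follows that $d(F(\tau,s),F(\tau',s))=o(\rho)$.

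The points with this property have null image. Indeed, fix $\varepsilon>0$ and such a point. For $r$ below a threshold depending on the point, let $Q$ be an $r\times\varepsilon^2r^2$ rectangle containing it. Every point of $A\cap Q$ is within distance $C\varepsilon r$ of $A_s\times\{s\}$, so $\operatorname{diam}F(A\cap Q)\le C\varepsilon r$. Now $A$ is covered by $C\varepsilon^{-2}r^{-3}$ such rectangles. The points whose threshold exceeds $1/j$ thus have image of measure at most $C\varepsilon$. Let $j\to\infty$, and then $\varepsilon\to0$. ∎

**Lemma 15.** *Let $F:A\to\mathbb H^1$ be Lagrangian. The image of $A\cap\{\partial_sG=0\}$ is $\mathcal H$-null, and almost every other point of $A$ is conical.*

*Proof.* Consider only points where $\partial_sG$ exists and $s$ is a density point of $A^t$.

Suppose $\partial_sG(t,s)=0$. For small $r$, let $Q$ be an $\varepsilon r\times r^2$ rectangle containing $(t,s)$. Every point of $A\cap Q$ is within $C\varepsilon r$ of some $(t,s'')\in A$ with $|s''-s|\le2r^2$ and $|G(t,s'')-G(t,s)|\le\varepsilon^2r^2$. So $F(A\cap Q)$ lies within $C\varepsilon r$ of the segment $\{(t,v,G(t,s)):|v-U(t,s)|\le Cr\}$. It is therefore covered by $C/\varepsilon$ sets of diameter $C\varepsilon r$. There are $C\varepsilon^{-1}r^{-3}$ rectangles, and we conclude as in the previous proof.

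Suppose $|\partial_sG(t,s)|>2c>0$. Let $(t',s')\in A$ be near $(t,s)$, put $h=|s'-s|$, and choose $s''\in A^t$ with $|s''-s'|=o(h)$. Apply (2.2) to $a=F(t,s)$, $a'=F(t',s')$ and $a''=F(t,s'')$:
$$ch\le|R(a,a')|+C|t'-t|^2+o(h)+Ch^{1/2}|t'-t|.$$
Thus $h^{1/2}\le C'(|t'-t|+|R(a,a')|^{1/2})$, and the point is conical. ∎

## 3. Flat graphs are covered by bi-Lipschitz images, if (D) holds

Let $u$ be as in Theorem 11, with graph $S$. Constants may depend on $u$ and $n$. We prove a quantitative statement.

**Lemma 16.** *There is $C$ such that, for all large $m$ and all $a\in S$, the set $S\cap B(a,C2^{-m})$ contains a $C$-bi-Lipschitz image of a compact set $A\subset\mathbb W$ with $|A|\ge2^{-m(2n+1)}/C$.*

*Proof of Theorem 11.* Choose a countable union $E\subset S$ of compact bi-Lipschitz images which is maximal up to null sets. By Lemma 16 and Ahlfors regularity, $S\setminus E$ has no density points. Hence it is null. ∎

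### 3.1. Regularized characteristics

For large $k$ define $r_k$ by $r_k\beta(r_k)^{-3/5}=2^{-k}$, and put $\beta_k=\beta(r_k)$. By Definition 5 and (D),
$$T_k=2^{-k},\qquad 2\le r_k/r_{k+1}\le3,\qquad \textstyle\sum_k\delta_k^2<\infty.$$
Consecutive terms of each sequence in Notation 6 are comparable.

On $N$ we use the left invariant frame $X_i=\partial_{x_i}+y_i\partial_z$, $Y_i=\partial_{y_i}$, $Z=\partial_z$. For $n=1$ only $Z$ is present. Let $D^j$ denote any product of these fields of total degree $j\le4$, where $Z$ has degree two.

Let $u_k(t,\cdot)$ be the group convolution of $u(t,\cdot)$ with a smooth even mollifier supported in $B_N(0,r_k)$, taken so that left invariant derivatives fall on the mollifier. This operation preserves affine functions of $(x,y)$. Flatness on slices and the Lipschitz bound give
$$|u_k-u|\le Cb_k,\qquad |D^1u_k|\le C,\qquad|D^ju_k|\le Cb_kr_k^{-j}\ \ (j\ge2),\qquad|D^j(u_k-u_{k-1})|\le Cb_kr_k^{-j}\ \ (j\ge0).\tag{3.1}$$

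To a function $f$ on $N$ we associate the contact vector field
$$V_f=fZ+\sum_i\big((X_if)Y_i-(Y_if)X_i\big).$$
A *$k$-curve* is a solution of $\dot\gamma=V_{u_k(t,\cdot)}(\gamma)$. The field is continuous in $t$ and smooth in $\xi$. Its horizontal part is bounded and $u_k$ grows at most linearly, so these curves are global. Denote by $\Psi^k_{\tau,\tau'}$ the flow from time $\tau$ to time $\tau'$.

A tangent vector $e$ transported by the flow of $V_f$, written in our frame, solves $\dot e=[e,V_f]$, where $e$ is frozen as a left invariant field in the bracket. Since $[Y_i,X_i]=Z$, the brackets $[X_i,V_f]$ and $[Y_i,V_f]$ are horizontal, with coefficients of the form $\pm D^2f$. Moreover $[Z,V_f]=V_{Zf}$.

The flows therefore preserve horizontal vectors, and their differentials are block triangular. For a composition $\Psi$ of flows, let $M(\Psi)$ be the block diagonal part of its differential; for $n=1$ it is just $\Psi'$. It obeys the chain rule. Along a $k$-curve it solves $\dot M=B_kM$, where the entries of $B_k$ are of the form $\pm D^2u_k$. By (3.1) and (1.3),
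$$|B_k|\le C\frac{\delta_k}{T_k},\qquad|B_k(\tau,\xi)-B_k(\tau,\xi')|\le C\frac{\delta_k}{T_k}\,\frac{d_N(\xi,\xi')}{r_k}.\tag{3.2}$$

If $|M(\Psi)-\mathrm{Id}|\le1/2$ on $B_N(\xi,r)$, then
$$\tfrac12d_N(\xi,\xi')\le d_N(\Psi\xi,\Psi\xi')\le2d_N(\xi,\xi')\qquad\text{for }\xi'\in B_N(\xi,r).\tag{3.3}$$
For $n=1$ this is the mean value theorem. For $n\ge2$, the upper bound follows by mapping a geodesic issued from $\xi$. For the lower bound, pull back a horizontal path from $\Psi\xi$ to $\Psi\xi'$ and stop it when it reaches distance $d_N(\xi,\xi')$ from $\xi$. In particular, for large $k$ the map $\Psi^k_{\tau,\tau'}$ is 2-bi-Lipschitz on $N$ when $|\tau'-\tau|\le T_k$.

**Lemma 17.** *Let $\gamma$ be a $k$-curve.*

1. *If a $(k-1)$-curve $\tilde\gamma$ meets $\gamma$ at some time of an interval $I$ of length $T_k$, then on $I$*
$$d_N(\gamma,\tilde\gamma)\le C\ell_k,\qquad|B_k(\tau,\gamma)-B_k(\tau,\tilde\gamma)|\le C\delta_k^2/T_k.$$
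2. *For all $t,t'$ one has $d_u\big((t,\gamma(t)),(t',\gamma(t'))\big)\le C(|t'-t|+b_k)$.*

*Proof.* (1) Put $f_\lambda=u_{k-1}+\lambda(u_k-u_{k-1})$ for $\lambda\in[0,1]$. Let $\gamma^\lambda$ be the trajectory of $V_{f_\lambda}$ through the meeting point. Then $e=\partial_\lambda\gamma^\lambda$ vanishes at the meeting time and solves
$$\dot e=[e,V_{f_\lambda}]+V_{u_k-u_{k-1}}.$$
Use the norm $|e|_k=|e_H|/r_k+|e_Z|/r_k^2$, where $e_H$ and $e_Z$ are the horizontal and vertical parts. By (3.1), $|\dot e|_k\le C(\delta_k/T_k)(|e|_k+1)$. Hence $|e|_k\le C\delta_k$ on $I$.

So $\gamma(\tau)$ and $\tilde\gamma(\tau)$ are joined by a path of $|\cdot|_k$-length at most $C\delta_k$. By scaling, their distance is at most $C\delta_k^{1/2}r_k=C\ell_k$. By (3.1), $B_k$ varies along the path by at most $C\delta_k\cdot\delta_k/T_k$.

(2) Let $h=|t'-t|$, and let $D$ be the maximum of $d_u((t,\gamma(t)),(\tau,\gamma(\tau)))$ for $\tau$ between $t$ and $t'$. Along $\gamma$ one has $|\dot x|+|\dot y|\le C$ and $\dot z-y\cdot\dot x=u_k$. The term $R$ in $d_u$ thus equals
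$$\int_t^\tau\big[(y-y(t))\cdot\dot x+u_k-u(t,\gamma(t))\big]=O\big(h^2+h(D+b_k)\big).$$
Therefore $D\le Ch+C\sqrt{h(D+b_k)}$, which gives the claim. ∎

### 3.2. Construction of the parameterization

*Proof of Lemma 16.* Let $a$ lie above $(t_0,\xi_0)$.

*1: Random restarting times.* Set $I_m=[t_0,t_0+T_m)$ and $c(I_m)=t_0$. In every proper dyadic subinterval $I$ of $I_m$ choose a point $c(I)$, uniformly and independently. For $t\in I_m$ and $k\ge m$, let $I_k$ be the dyadic interval of length $T_k$ containing $t$, and let $c_k=c(I_k)$. Define
$$H_m=\mathrm{id},\qquad H_{k+1}=\Psi^k_{c_k,c_{k+1}}\circ H_k,\qquad G^k_\tau=\Psi^k_{c_k,\tau}\circ H_k\quad(\tau\in I_k).$$
The maps $H_k$ and $G^k_\tau$ depend on $t$ only through $I_k$. For $\xi\in N$, the curve $\gamma_k(\tau)=G^k_\tau\xi$ is a $k$-curve, and for $k>m$ it meets $\gamma_{k-1}$ at time $c_k$. By Lemma 17, the limit $G_t=\lim_kG_t^k$ exists, and
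$$d_N(G_t\xi,G^k_t\xi)\le C\ell_k\qquad\text{for all }t,\xi.\tag{3.4}$$
Let $F(t,\xi)$ be the point of $S$ above $(t,G_t\xi)$.

*2: Cancellation of the distortions.* Fix $\xi$, and take $t$ uniform in $I_m$ and independent of the points $c(I)$. Put $M_k=M(H_k)(\xi)$. Then $M_{k+1}=P_kM_k$, where $P_k=M(\Psi^k_{c_k,c_{k+1}})(H_k\xi)=\mathrm{Id}+O(\delta_k)$. For $k>m$, (3.2) and Lemma 17(1) give
$$P_k=\mathrm{Id}+Q_k+O(\delta_k^2),\qquad Q_k:=\int_{c_k}^{c_{k+1}}B_k(\tau,\gamma_{k-1}(\tau))\,d\tau=O(\delta_k).$$

Let $\mathcal F_k$ be the $\sigma$-algebra generated by $I_k$ and by the $c(I)$ with $|I|>T_k$. Both $\gamma_{k-1}$ and $M_{k-1}$ are $\mathcal F_k$-measurable. Given $\mathcal F_k$, each of $c_k$ and $c_{k+1}$ is uniform in $I_k$. Hence $\mathbb E[Q_k\mid\mathcal F_k]=0$. Moreover $Q_k$ is $\mathcal F_{k+2}$-measurable.

Let $\tilde M_k=M_k$ if $|M_k|\le2$, and $\tilde M_k=0$ otherwise. The even terms and the odd terms of $\sum Q_k\tilde M_{k-1}$ form two martingales. By Doob's inequality,
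$$\mathbb E\sup_K\Big|\sum_{m<k\le K}Q_k\tilde M_{k-1}\Big|^2\le C\sum_{k\ge m}\delta_k^2 .$$
For large $m$, all these partial sums have norm at most $1/8$ with probability at least $3/4$. On this event
$$|M_k-\mathrm{Id}|\le1/4\qquad\text{for all }k\ge m.\tag{3.5}$$
Indeed, suppose that (3.5) holds up to $K$. Then $M_{k+1}-M_k=Q_k\tilde M_{k-1}+O(\delta_k^2)$ for $m<k\le K$. Summing,
$$|M_{K+1}-\mathrm{Id}|\le C\delta_m+\tfrac18+C\sum_{k\ge m}\delta_k^2\le\tfrac14 .$$

*3: Choice of the domain.* By (1.3), the condition
$$\operatorname{dist}(t,\partial I_k)\ge\ell_k\qquad\text{for all }k\ge m\tag{3.6}$$
fails with probability at most $2\sum_{k\ge m}\delta_k^2\le1/4$. By Fubini's theorem we can fix the points $c(I)$ so that (3.5) and (3.6) hold on at least half of $I_m\times B_N(\xi_0,T_m)$. Let $A$ be a compact subset of this set, with at least half of its measure. Then $|A|\ge T_m^{2n+1}/C$. By (3.4) and Lemma 17(2) with $k=m$, we have $F(A)\subset B(a,CT_m)$.

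*4: Distortion near a point of $A$.* Let $(t,\xi)\in A$. We claim that $|M(H_k)-\mathrm{Id}|\le1/2$ on $B_N(\xi,r_k)$ for all $k\ge m$.

This is clear for $k=m$. Assume it for all $j<k$. Take $\xi'\in B_N(\xi,r_k)$, and mark with a prime the matrices computed at $\xi'$. By (3.3), $d_N(G^j_\tau\xi,G^j_\tau\xi')\le4r_k$ on $I_j$. By (3.2), $|P_j'-P_j|\le C\delta_jr_k/r_j$. Since
$$M_{j+1}^{-1}M'_{j+1}-M_j^{-1}M'_j=M_{j+1}^{-1}(P'_j-P_j)M_j',$$
summing over $m\le j<k$ gives $|M_k^{-1}M_k'-\mathrm{Id}|\le C\delta_m$. Together with (3.5), this proves the claim for large $m$.

*5: Estimate at a fixed time.* Let $(t,\xi)\in A$, $\xi'\in N$ and $\rho=d_N(\xi,\xi')>0$. Choose $k\ge m$ with $r_{k+1}<\rho\le r_k$, or $k=m$ if $\rho>r_m$. By Step 4 and (3.3), or because $H_m=\mathrm{id}$,
$$\rho/4\le d_N(G^k_t\xi,G^k_t\xi')\le4\rho .$$
The error in (3.4) is at most $C\beta_m^{1/5}\rho$. Hence, for large $m$,
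$$d(F(t,\xi),F(t,\xi'))\approx d_N(\xi,\xi').\tag{3.7}$$

*6: Estimate in time.* Let $t\ne t'$ satisfy (3.6), and let $I_k$ be the smallest dyadic interval containing both. Then $|t'-t|\ge\ell_{k+1}\ge\ell_k/C\ge b_k/C$. By (3.4) and Lemma 17(2), for every $\xi'\in N$,
$$d(F(t,\xi'),F(t',\xi'))\le C|t'-t|.\tag{3.8}$$
Estimates (3.7) and (3.8) show that $F$ is Lipschitz on $A$. They also give
$$d(F(t,\xi),F(t',\xi'))\ge d_N(\xi,\xi')/C-C|t'-t|.$$
The left side is at least $|t'-t|/C$ as well, so $F$ is bi-Lipschitz on $A$. ∎

## 4. Regular hypersurfaces can be purely unrectifiable, if (D) fails

We prove Theorem 12. Let $\Lambda$ be a large absolute constant, and set
$$r_k=\Lambda^{-k},\qquad\beta_k=\min\{\beta(r_k),k^{-5/4}\}\qquad(k\ge1).$$
Then
$$\Lambda^{-1/2}\beta_k\le\beta_{k+1}\le\beta_k,\qquad\sum\beta_k<\infty,\qquad\sum\beta_k^{4/5}=\infty.\tag{4.1}$$
For the last assertion, note that $\alpha_k=\beta(r_k)^{4/5}$ is nonincreasing with infinite sum. By Cauchy's condensation test $\sum_j\min\{2^j\alpha_{2^j},1\}=\infty$, and hence $\sum_k\min\{\alpha_k,1/k\}=\infty$. The scales thus satisfy the assumptions of Lemma 9.

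### 4.1. The case $n\ge2$: a cylinder

Let $u=\phi(x_1)$, where
$$\phi(s)=\sum_kb_k\sin(s/r_k).$$
By (4.1), $\phi$ is $C^1$ with bounded derivative. So the graph $S$ is intrinsic Lipschitz and $\mathbb H$-regular. The first $k$ terms of the series have second derivative $O(b_kr_k^{-2})$, and the others sum to $O(b_k)$. Hence $u$ is $\beta$-flat.

**Lemma 18.** *If $\Phi\in C^{1,1}(\mathbb R^2)$ has compact support, then the set $\{\partial_t\Phi(t,s)=\phi(s)\}$ is negligible.*

*Proof.* Suppose that it contains a compact set $A$ with $|A|>0$. Put $\sigma_k=\pi r_k$. For large $\Lambda$,
$$\big|\Delta^3_{\sigma_k}\phi(s)+8b_k\sin(s/r_k)\big|\le\sigma_k^3\sum_{j<k}b_jr_j^{-3}+8\sum_{j>k}b_j\le b_k.$$
So $|\Delta_{\sigma_k}^3\phi|\ge3b_k$ on $O_k=A\cap\{|\sin(s/r_k)|\ge1/2\}$, and $|O_k|\to\frac23|A|$. By Lemma 8, we may apply Lemma 9 with $E_k=\Delta^3_{\sigma_k}\Phi$. Let $k$ and $(t,s)$ be given by it.

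On each of the four sections, $\partial_t\Phi-\phi$ vanishes on $A$, and it is at most $C|J|$ in absolute value on a gap $J$. Integrate from $t$ to $t+T_k$ and take third differences:
$$\big|E_k(t+T_k,s)-E_k(t,s)-T_k\Delta^3_{\sigma_k}\phi(s)\big|\le C\varepsilon\ell_k^2 .$$
Since $T_kb_k=\ell_k^2$, this gives $3\le(C+2)\varepsilon$, which is false for small $\varepsilon$. ∎

*Proof of Theorem 12 for $n\ge2$.* Suppose that $F:A\to S$ is Lipschitz, with $A$ compact and $\mathcal H(F(A))>0$.

*1: Choice of an abelian subgroup.* By Theorem 7(c), $L_w$ is injective on a set of density points of $A$ of positive measure. At such a point, differentiate the identity $F_v=\phi(F_{x_1})$. We find that $L_w$ maps the horizontal layer $\mathbb R\partial_t\oplus\mathbb R^{2n-2}$ of $\mathbb W$ onto a hyperplane $\Sigma=\{v=\kappa x_1\}$ of $\mathbb R^{2n}$. Two vectors commute if and only if their images do.

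Let $K$ be the kernel of $q\circ L_w$ in this layer. Its image $L_wK$ is the space of the $y$ variables, which is commutative and has dimension $n-1$. No nonzero vector of this space commutes with all of $\Sigma$, while $L_w\partial_t$ does. Hence $\partial_t\notin K$, and $K$ projects isomorphically onto a Lagrangian subspace of the symplectic space $\mathbb R^{2n-2}$.

Choose a Lagrangian subspace $\Pi'$ transversal to it, within a fixed countable dense family. Then $\Pi=\mathbb R\partial_t\oplus\Pi'$ is commutative, and $q\circ L_w$ is invertible on $\Pi$. A single $\Pi$ works for a set of points $w$ of positive measure.

*2: The generating function.* The left cosets of $\exp\Pi$ are bi-Lipschitz copies of $\mathbb R^n$. By Fubini's theorem, one of them meets the above set in positive $n$-dimensional measure. There $q\circ F$ has an invertible differential, so it is bi-Lipschitz on a compact subset of positive measure.

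On the image of this subset we may regard the components $p,z$ of $F$ as functions of $q$. The Lipschitz bound for $F$ gives exactly the hypothesis of Theorem 7(d). We obtain a compactly supported $\Phi\in C^{1,1}(\mathbb R^n)$ with $\partial_t\Phi=v=\phi(x_1)$ on a set of positive measure. Freezing $x_2,\dots,x_{n-1}$, we contradict Lemma 18. ∎

### 4.2. The case $n=1$: a solution of the balance law

Set $h_k=r_k^2$ and $\tau_k=r_k/\beta_k$. Then
$$b_k\tau_k=h_k,\qquad T_k=\delta_k\tau_k,\qquad \tau_{k+1}\le\Lambda^{-1/2}\tau_k.$$
Fix a smooth 1-periodic function $\zeta$ with values in $[0,1]$, vanishing near the integers and equal to 1 on $[1/4,3/4]$.

Start from $u_0=0$. For $j\tau_k\le t<(j+1)\tau_k$, let $\eta_k(t,z)$ be the position at time $j\tau_k$ of the characteristic $\dot\gamma=u_{k-1}(t,\gamma)$ through $(t,z)$. Define the smooth functions
$$u_k=u_{k-1}+b_k\,\zeta(t/\tau_k)\sin(\eta_k/h_k).$$
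They converge uniformly to a bounded function $u$, and $|u-u_k|\le2b_k/\Lambda$.

**Lemma 19.** *The function $u$ solves* (1.1) *with a bounded continuous source. It is intrinsic Lipschitz and $\beta$-flat, and its graph $S$ is $\mathbb H$-regular.*

*Proof. 1: Space derivatives.* The flow $\Psi_{t'}$ of $u_k$ from time $t$ to time $t'$ satisfies
$$\Psi_{t'}'=\exp\int_t^{t'}\partial_zu_k(\tau,\Psi_\tau)\,d\tau,\qquad\Psi_{t'}''=\Psi_{t'}'\int_t^{t'}\partial_z^2u_k(\tau,\Psi_\tau)\,\Psi'_\tau\,d\tau.\tag{4.2}$$
We claim that, for $i=1,2$,
$$\frac{h_k^i}{b_k}\,\partial_z^iu_k=\zeta(t/\tau_k)\sin^{(i)}(\eta_k/h_k)+O(\Lambda^{-1/2}),\qquad\text{and so}\qquad|\partial_z^iu_k|\le\frac{2b_k}{h_k^i}.\tag{4.3}$$
This is clear for $k=1$. Assume the last bound for $k-1$. Formulas (4.2) for $u_{k-1}$, over a time at most $\tau_k\le\Lambda^{-1/2}\tau_{k-1}$, give
$$|\partial_z\eta_k-1|+h_k|\partial_z^2\eta_k|\le C\Lambda^{-1/2}.$$
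Also $b_{k-1}h_{k-1}^{-i}\le\Lambda^{-1/2}b_kh_k^{-i}$. This proves (4.3), with absolute constants, when $\Lambda$ is large.

*2: The source.* Let $D_k=\partial_t+u_k\partial_z$ and $g_k=D_ku_k$. Since $D_{k-1}\eta_k=0$ inside each strip,
$$g_k-g_{k-1}=\beta_k^2\sin(\eta_k/h_k)\big[\zeta'(t/\tau_k)+\zeta(t/\tau_k)\,\tau_k\partial_zu_k\big].\tag{4.4}$$
This is $O(\beta_k^2)$. So $g_k$ converges uniformly to a bounded continuous $g$, and (1.1) holds in the limit.

Differentiating (4.4) in $z$ and summing, we get $|\partial_zg_j|\le C\tau_j^{-2}$. Hence $D_j\partial_zu_j=\partial_zg_j-(\partial_zu_j)^2=O(\tau_j^{-2})$. For $k\ge j$, the operator $D_k$ differs from both $D_j$ and $D_{j-1}$ by $O(b_j)\partial_z$. Thus $t/\tau_j$, $\eta_j/h_j$ and $\tau_j\partial_zu_j$ all have $D_k$-derivative $O(1/\tau_j)$. Summing (4.4) over $j\le k$ gives $|D_kg_k|\le C/\tau_k$.

*3: Flatness.* Let $w=(t,z)$ and $w'=(t',z')$ satisfy $d_u(w,w')\le r_k$. Let $\gamma$ be the characteristic of $u_k$ through $w$. Since $\ddot\gamma=g_k$ is bounded, $|z'-\gamma(t')|\le Ch_k$. By (4.3), $|u(w')-u_k(t',\gamma(t'))|\le Cb_k$. Taylor's formula along $\gamma$, with $r_k^2/\tau_k=b_k$, then gives
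$$|u(w')-u(w)-g_k(w)(t'-t)|\le Cb_k .$$
As $u$ is bounded, it is intrinsic Lipschitz and $\beta$-flat.

Moreover $u(w')-u(w)-g(w)(t'-t)=o(d_u(w,w'))$ uniformly. Apply Theorem 7(b) with $\nu=(-g,1)$. The resulting function is strictly increasing in $v$ near $S$, so its zero set coincides with $S$ near $S$. ∎

*Proof of Theorem 12 for $n=1$.* Suppose that $S$ is not purely $\mathbb W$-unrectifiable.

*1: Normalization.* Lemmas 14 and 15 give a Lagrangian map with values in $S$ such that $\partial_sG\ne0$ on a subset of its domain of positive measure. Here $U=u(t,G)$. By Egorov's theorem we can restrict the map to a compact set $A$, with $|A|>0$, on which
$$|\Delta_\sigma G-\lambda\sigma|\le|\lambda|\sigma/10$$
for a constant $\lambda\ne0$ and all sufficiently small $\sigma>0$. Put
$$\theta=1/100,\qquad\sigma_k=\theta h_k/|\lambda|,\qquad E_k=\Delta^2_{\sigma_k}G.$$
By Lemma 8, $\sum r_k^{-4}\|E_k\|_2^2<\infty$.

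*2: Choice of three trajectories.* Let $\Omega_k$ be the set where $t/\tau_k\in[1/4,3/4]+\mathbb Z$ and $\sin(\eta_k/h_k)\le-1/2$. Since $1/2\le\partial_z\eta_k\le2$, this set asymptotically occupies at least a fixed fraction of every rectangle.

The compact set $K=\{(t,G(t,s)):(t,s)\in A\}$ has positive area, by the area formula on each line. Hence $\liminf|K\cap\Omega_k|>0$. As $G$ is Lipschitz in $s$, the sets $O_k=\{(t,s)\in A:(t,G(t,s))\in\Omega_k\}$ satisfy $\liminf|O_k|>0$.

Lemma 9 provides a large $k$ and a point $(t,s)\in O_k$. For $i=0,1,2$ put
$$z_i=G(t,s+i\sigma_k),\qquad z_i'=G(t+T_k,s+i\sigma_k).$$
Let $\Psi$ be the flow of $u_k$ from $t$ to $t+T_k$.

*3: The trajectories follow the flow.* On $[t,t+T_k]$, let $\gamma$ equal $G(\cdot,s+i\sigma_k)$ on the section of $A$ and be affine on its gaps. By (2.1), $\gamma$ is Lipschitz and $\dot\gamma=u(\cdot,\gamma)$ almost everywhere on the section. On a gap $J$, (2.1) and (1.2) give $|\dot\gamma-u(\cdot,\gamma)|\le C|J|$. Therefore
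$$\int_t^{t+T_k}|\dot\gamma-u_k(\cdot,\gamma)|\le2T_kb_k/\Lambda+C\varepsilon\ell_k^2 .$$
Since $T_k|\partial_zu_k|\le2\delta_k\to0$, Gronwall's lemma yields
$$|z_i'-\Psi(z_i)|\le(4/\Lambda+C\varepsilon)\,\ell_k^2.\tag{4.5}$$

*4: The flow is convex.* Let $|z-z_0|\le3\theta h_k$. At time $t$, the phase $\eta_k/h_k$ at $z$ differs from the one at $z_0$ by at most $6\theta$. During the time $T_k$, the phase changes along the flow by at most $2\delta_k$, and $t/\tau_k$ changes by $\delta_k$. By (4.3), $\partial_z^2u_k\ge b_k/(4h_k^2)$ along this trajectory, for large $\Lambda$ and $k$. By (4.2),
$$\Psi''(z)\ge\frac{T_kb_k}{5h_k^2}=\frac{\ell_k^2}{5h_k^2}.$$

*5: Conclusion.* Put $e=z_1-z_0$. Then $0.9\,\theta h_k\le|e|\le1.1\,\theta h_k$ and $z_2=z_0+2e+E_k(t,s)$. By Step 4 and the bound $\Psi'\le2$,
$$\Psi(z_2)-2\Psi(z_1)+\Psi(z_0)\ge(\theta^2/7-2\varepsilon)\,\ell_k^2 .$$
On the other hand, $z_2'-2z_1'+z_0'=E_k(t+T_k,s)\le\varepsilon\ell_k^2$. With (4.5) we get
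$$\theta^2/7\le16/\Lambda+C\varepsilon .$$
The constant $C$ depends on the map, but not on $\varepsilon$ or $k$. If $\Lambda>112/\theta^2$ and $\varepsilon$ is small, this is a contradiction. ∎

## Appendix A. Two summability estimates

*Proof of Lemma 8.* Apply Plancherel's theorem in the variable $s$. For every frequency $\omega$, summing two geometric series gives
$$\sum_k\sigma_k^{-2j}\min\{2,\sigma_k|\omega|\}^{2j+2}\le C|\omega|^{2j}.\qquad∎$$

*Proof of Lemma 9.* Let $A(k)$ be the set of $(t,s)\in A$ such that $(t+T_k,s)\in A$. Then $|A\setminus A(k)|\to0$. On $A(k)$ consider the Borel function
$$\Gamma_k(t,s)=4\int_t^{t+T_k}\operatorname{dist}(\tau,A_s)\,d\tau=\sum|J|^2,$$
where the sum runs over the gaps of $A_s$ in $[t,t+T_k]$. A given gap is counted for a set of times $t$ of measure at most $T_k$. Since $\delta_k^2T_k=\ell_k$,
$$\sum_k\delta_k^2\int_{A(k)}\min\Big\{1,\frac{\Gamma_k}{\ell_k^2}\Big\}\le\int\sum_{J}\sum_k\min\Big\{\ell_k,\frac{|J|^2}{\ell_k}\Big\}\,ds\le4\int\sum_J|J|\,ds<\infty,$$
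where $J$ now runs over all the gaps of $A_s$. By (1.3), also
$$\sum_k\delta_k^2\,\|E_k/\ell_k^2\|_2^2=\sum_kr_k^{-4}\|E_k\|_2^2<\infty .$$

As $\sum\delta_k^2=\infty$, there is a subsequence along which both $\int_{A(k)}\min\{1,\Gamma_k/\ell_k^2\}$ and $\|E_k/\ell_k^2\|_2$ tend to zero. Moreover $|A\setminus(A-(0,i\sigma_k))|\to0$ for each $i$. Along the subsequence, the points of $A$ where one of the required conditions fails thus have measure tending to zero. They cannot cover $O_k$. ∎

## Nomenclature

- $\mathbb W$, $N$: the vertical hyperplane and its time slice, Notation 2.
- $R$, $d_u$: vertical increment and graph distance, Notation 1 and Definition 3.
- $\beta$: gauge of flatness, Definition 5.
- $b_k$, $T_k$, $\ell_k$, $\delta_k$: height, travel time, interruption length and distortion at scale $r_k$, Notation 6.
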